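\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\err}{Err^2}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Alg}{\mathcal{A}}

\begin{document}

\title{On the Power of Multiple Passes in Turnstile Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A scheme that takes linear measurements of $x\in\Z^n$ in $p$ adaptive rounds can be run as a $p$-pass algorithm on a stream of insertions and deletions. We prove the converse for streams of polynomial length. Every $p$-pass algorithm with $S\ge\log n$ bits of space can be simulated by
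\begin{itemize}
\item a $p$-round scheme with $O(pS)$ measurements per round, all with coefficients in $\{-1,0,1\}$, and
\item a $p$-round scheme with $O(pS/\log n)$ real measurements in total, if the problem tolerates an inverse polynomial perturbation of its input.
\end{itemize}
Simulations of this kind were known for one pass, or for streams of doubly exponential length.

We use the second simulation to determine how much extra passes help in sparse recovery. For every constant $p$, $\ell_2/\ell_2$ recovery with a large constant approximation factor takes $\Theta(k\log^{1/p}(n/k))$ measurements in $p$ rounds, and $\Theta(k\log^{1+1/p}n)$ bits in $p$ passes when $k\le n^{0.99}$. For every $p$, constant or not, finding the majority item of a stream with deletions takes $\Theta(\log^{1+1/p}n)$ bits. In particular, logarithmic space requires $\Theta(\log\log n)$ passes.
\end{abstract}

\section{Introduction}

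In the \emph{turnstile} model, a vector $x\in\Z^n$ is given as a stream of increments and decrements of its coordinates. The basic tool in this model is the linear sketch $Ax$, which is easy to maintain under updates. An algorithm with several passes can use a new matrix in each pass, chosen according to the results so far. Thus \emph{adaptive} linear measurements yield multi-pass algorithms.

Indyk, Price and Woodruff~\cite{IPW} showed that this is useful for \emph{sparse recovery}, where one wants $x^*$ with
\begin{equation}\label{e:l2}
\|x-x^*\|_2\le C\min_{k\text{-sparse }x'}\|x-x'\|_2 .
\end{equation}
Non-adaptive schemes need $\Omega(k\log(n/k))$ measurements~\cite{DIPW}, while theirs uses $O(k\log\log(n/k))$. On a stream, it finds a dominant coordinate with $O(\log n)$ bits and $O(\log\log n)$ passes, whereas one pass requires $\Omega(\log^2n)$ bits~\cite{JST}.

Lower bounds for adaptive measurements followed. Price and Woodruff~\cite{PW} proved that $p$ rounds require $\Omega(p\log^{1/p}n)$ measurements for $k=1$. For constant $p$, Kamath and Price~\cite{KP19} proved the bound $\Omega(k\log^{1/p}(n/k))$ when $k<2^{\log^{1/p}(n/k)}$, and an upper bound larger by a factor $\log^*k$. These results do not constrain streaming algorithms, which may use their memory in non-linear ways. Can a multi-pass algorithm do anything that adaptive measurements cannot?

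For one pass the question is well understood. Li, Nguyen and Woodruff~\cite{LNW}, building on~\cite{Gan}, reduced turnstile algorithms to linear sketches, assuming correctness on streams of doubly exponential length. Hosseini, Lovett and Yaroslavtsev~\cite{HLY} obtained polynomial length for modular updates. Jiang, Liu and Yu~\cite{JLY} recently obtained it over the integers, and combined it with~\cite{GLWYZ} to transfer lower bounds for real sketches. The equivalence fails if the streams are very short or their intermediate values are very small~\cite{KP20}. For several passes, the only general reduction we know of is that of Ai, Hu, Li and Woodruff~\cite{AHLW}, which again needs doubly exponential length.

\paragraph{Results}
We answer the question for streams of polynomial length, and derive tight tradeoffs between passes and space.
\begin{enumerate}
\item \emph{Passes are rounds} (Theorem~\ref{t:main}). For any problem, a $p$-pass, $S$-bit algorithm can be simulated in $p$ rounds with $O(pS)$ integer measurements per round. If the input may be slightly perturbed, $O(pS/\log n)$ real measurements suffice in total, which is $O(1)$ per word of memory per pass. The simulations hold for every input, and $p$ may be polynomially large.
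\item \emph{Sparse recovery} (Theorem~\ref{t:sparse} and Corollary~\ref{c:sparse}). For constant $p$ and a large constant $C$, the complexity of~\eqref{e:l2} is $\Theta(k\log^{1/p}(n/k))$ measurements in $p$ rounds. This removes the restriction on $k$ and the $\log^*k$ gap in~\cite{KP19}. For $k\le n^{0.99}$, the complexity is $\Theta(k\log^{1+1/p}n)$ bits in $p$ passes.
\item \emph{Majority} (Theorem~\ref{t:maj}). Finding a coordinate that holds more than half of the mass of a non-negative vector takes $\Theta(\log^{1+1/p}n)$ bits, for all $p$. We know of no earlier bound beyond $\Omega(\log n)$, even for two passes.
\end{enumerate}

\paragraph{Implications}
\begin{itemize}
\item Up to a factor $O(p^2\log n)$ in space, and with no change in the number of passes, every turnstile algorithm is an adaptive linear sketch. This includes algorithms for strict turnstile streams and for dynamic multigraphs.
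\item A lower bound of $m$ real measurements in $p$ rounds, for a problem that tolerates perturbation, becomes a lower bound of order $(m/p)\log n$ bits in $p$ passes.
\item The majority bound also applies to $\ell_q$ heavy hitters and $\ell_q$ sampling for all $q\ge1$. So the $O(\log\log n)$ passes of the $1$-sparse recovery algorithm of~\cite{IPW} are optimal among \emph{all} algorithms with logarithmic space.
\end{itemize}
Our results concern space and measurements only. The simulation and our sparse recovery decoder are not time-efficient, and we have not optimized the exponent in the stream length. For $p=1$, the exact sketch of~\cite{JLY} is smaller than ours by a logarithmic factor when measured in bits.

\paragraph{Techniques}
As in~\cite{HLY,JLY}, we feed the algorithm many independent random blocks, followed by a final block that corrects the sum to $x$. Given the states at the block boundaries, the random blocks remain independent, and their sum is nearly invariant under many shifts. With one pass, it is enough to measure $x$ modulo those shifts.

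A second pass breaks this argument. Once the final block has been read, the random blocks are correlated with each other and with $x$, and every later state depends on $x$. However, the final block emits only $pS$ bits. We split the random blocks into many groups and show that a random group is almost unaffected by those bits, as in parallel repetition~\cite{Raz}. That group can be simulated without knowing $x$. The rest of the stream sees $x$ only after it is masked by the group's sum, and the simulator may draw this mask afresh in every pass.

We find the invariant shifts without Fourier analysis. An entropy increment argument in the style of~\cite{KV} gives a dense set whose differences are almost-periods of the mask (cf.~\cite{CS}). A maximal dissociated set of coordinates (cf.~\cite{Cha}) then yields the measurements. A greedy volume argument (cf.~\cite{DPW}) lets the rounds share their real measurements.

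Our measurement lower bounds follow the plan of~\cite{PW}, which is to show that a round multiplies the information by a bounded factor. For large $k$, the new step is to reveal the few best-located coordinates and to control the correlations among the others by a martingale. For majority, the noise must be sparse, so the scheme might learn to avoid it. We show that it cannot.

\section{Preliminaries}

Logarithms are base $2$, and $n$ is sufficiently large.

\begin{definition}
A \emph{stream} is a sequence of updates $\pm e_i$, and its \emph{frequency vector} is their sum. It is \emph{strict} if all partial sums are non-negative. A \emph{$p$-pass, $S$-bit algorithm} reads the stream $p$ times and keeps a state in $\{0,1\}^S$. Its transitions are arbitrary, and may depend on the pass number and on a read-only random string that is not charged as space. Its output is a function of the final state and the random string.
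\end{definition}

\begin{definition}
In each round, a \emph{$p$-round scheme} chooses vectors $\theta\in\R^n$ from its randomness and the earlier answers, and receives the measurements $\langle\theta,x\rangle$. The number of vectors in a round may also depend on the earlier answers.
\end{definition}

Complexities refer to success probability $2/3$. Space complexities refer to streams of length at most $n^c$, where $c$ is any sufficiently large constant. We write $\err(x,k)=\min_{k\text{-sparse }x'}\|x-x'\|_2^2$.

We use the chain rule, convexity of relative entropy, Fano's inequality, Pinsker's inequality $\TV\le\sqrt{\KL}$, and three further standard facts:
\begin{itemize}
\item Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals.
\item The total variation distance between two random sequences is at most the sum, over the steps, of the expected distance between the two conditional laws of that step. The expectation is under the first sequence.
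\item (Donsker--Varadhan.) If $U'$ is a copy of $U$ independent of $V$, and $f>0$, then
\begin{equation}\label{e:dv}
\E\log f(U,V)\le I(U;V)+\log\E f(U',V).
\end{equation}
\end{itemize}

\begin{lemma}\label{l:channel}
Let $\mu\in\R^m$ and an integer $\ell\ge0$ be functions of a random variable $U$. Let $Y=\mu+N(0,I_m)$, with independent noise. Then
\[
I(U;\ell,Y)\le 1+(m+1)\E\ell+\E[4^{-\ell}\|\mu\|_2^2].
\]
In particular, $I(U;Y)\le O(m)\,(1+\E\log(1+\|\mu\|_2))$.
\end{lemma}
\begin{proof}
Comparing with the law $2^{-\ell-1}$ gives $H(\ell)\le1+\E\ell$. Also, $I(U;Y\mid\ell)$ is at most the expectation of $\KL(N(\mu,I)\,\|\,N(0,4^\ell I))\le m\ell+4^{-\ell}\|\mu\|_2^2$. For the last claim, take $\ell=\lceil\log(1+\|\mu\|_2)\rceil$.
\end{proof}

\begin{lemma}\label{l:fix}
Suppose a $p$-round scheme with at most $m$ measurements succeeds with probability $1/2$ on some input distribution, and let $s=\lceil m/p\rceil\ge1$. Then there are fixed $m_1,\dots,m_p\ge s$ with $\sum m_r\le2ps$, and a deterministic scheme that succeeds with probability at least $4^{-p}/2$ using at most $m_r$ measurements in round $r$ and at most $m$ in total. All its measurement vectors together are orthonormal.
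\end{lemma}
\begin{proof}
Fix the randomness, and round the size of each round up to a positive multiple of $s$. The rounded sizes sum to at most $2ps$, so there are at most $\binom{2p}{p}\le4^p$ patterns. Choose the pattern that is most likely among successful runs, and abort any run about to exceed it. Then apply Gram--Schmidt.
\end{proof}

\section{From passes to rounds}

This section proves the simulation theorem.

\begin{theorem}\label{t:main}
Let $\Alg$ be a $p$-pass, $S$-bit algorithm on $\Z^n$, and let $L\ge\max\{n,pS,100\}$ be an integer. In each case below there are a randomized $p$-round scheme and, for every allowed input $x$, a distribution $\mathcal D_x$ on streams of length at most $L^{72}$. The output of the scheme on $x$ is within total variation distance $10/L$ of the output of $\Alg$ on $\mathcal D_x$.
\begin{enumerate}
\item \emph{(Exact.)} The inputs are $x\in\Z^n$ with $\|x\|_\infty\le L$, and the streams have frequency vector $x$. The scheme makes at most $pS+\log(6L)$ measurements per round, with coefficients in $\{-1,0,1\}$.
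\item \emph{(Real.)} The inputs are $x\in\R^n$ with $\|x\|_2\le1$, and the frequency vector $v$ of each stream satisfies $\|L^{-12}v-x\|_2\le1/L$. The scheme makes at most $2pS/\log L+4$ measurements in total.
\end{enumerate}
If $x\ge0$, the streams are strict.
\end{theorem}

The distributions $\mathcal D_x$ will not depend on $\Alg$. The scheme starts by drawing the random string of $\Alg$, so we may assume that $\Alg$ is deterministic. Set
\[
G=L^5,\qquad T=L^{63},\qquad \eta=L^{-28},\qquad Q=L^{12},\qquad \Omega=\{0,\dots,L^2-1\}^n .
\]
In the exact case let $y=x$ and $\sigma=1$. In the real case let $y=\lfloor Qx\rfloor$ and $\sigma=L^5$.

\subsection{The stream and the simulator}

For $g\in[G]$ and $t\in[T]$, draw $X_{g,t}$ uniformly from $\Omega$ and $W_g$ uniformly from $\{0,\dots,\sigma-1\}^n$, all independently. \emph{Group $g$} and its \emph{mask} are
\[
\Xi_g=(X_{g,1},\dots,X_{g,T},W_g),\qquad M_g=W_g-\sum_tX_{g,t}.
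\]
The stream consists of the \emph{ordinary blocks} $X_{g,t}$ in lexicographic order, followed by the \emph{final block}
\[
X_*=y+\sum_gM_g .
\]
Each block is written coordinate by coordinate, with the fewest possible updates. The frequency vector is $y+\sum_gW_g$. In the real case, each of its coordinates is within $G\sigma=L^{10}$ of that of $Qx$. The ordinary blocks use at most $L^{71}$ updates, all of them insertions. The claims about length, frequency vector and strictness follow.

The \emph{transcript} lists the state of $\Alg$ after each block of each pass. For a prefix $\tau$ of the transcript, a value of a block is \emph{consistent} with $\tau$ if it causes all the transitions that $\tau$ records for that block. Let $\Omega_{g,t}(\tau)$ be the set of consistent values of $X_{g,t}$. Let $\pi_\tau$ be the product law of $\Xi=(\Xi_g)_g$ under which each $X_{g,t}$ is uniform on $\Omega_{g,t}(\tau)$ and each $W_g$ has its original law.

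Let $P$ be the joint law of $\Xi$ and the transcript. Let $P'$ be their joint law in a modified run, where each of the $p$ states after the final block is replaced by a fresh uniform string. Then $P\le2^{pS}P'$ pointwise, so
\begin{equation}\label{e:kl}
\KL(P\,\|\,P')\le pS .
\end{equation}
Under $P'$, the law of $\Xi$ given a prefix $\tau$ is exactly $\pi_\tau$.

Once a group $g$ is chosen, write the transcript as $\beta_0,\alpha_1,\beta_1,\dots,\alpha_p,\beta_p$, where $\alpha_j$ lists the $T$ states produced by group $g$ in pass $j$. Let $\tau_j$ be the prefix ending with $\alpha_j$, and let $\tau_j^-$ be the prefix ending with $\beta_{j-1}$.

\begin{lemma}\label{l:group}
For each $j$, both
\[
\TV\big(P(\alpha_j\mid\tau_j^-),\,P'(\alpha_j\mid\tau_j^-)\big)
\qquad\text{and}\qquad
\TV\big(P(\Xi_g\mid\tau_j),\,\pi_{\tau_j}(\Xi_g)\big)
\]
have expectation at most $L^{-2}$, over a uniform $g$ and a transcript drawn from $P$.
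\end{lemma}
\begin{proof}
We show that in each case the expected relative entropies, summed over $g$, are at most $pS$. Pinsker's and Jensen's inequalities then give the bound $\sqrt{pS/G}\le L^{-2}$.

For the first quantity, the segments $\alpha_j$ of different groups are disjoint. So the claim follows from~\eqref{e:kl} and the chain rule.

For the second, let $\tau^+$ be the prefix that ends just before the final block of pass $j$. It does not depend on $g$. Group $g$ makes no transition between $\tau_j$ and $\tau^+$, so $\pi_{\tau_j}(\Xi_g)=\pi_{\tau^+}(\Xi_g)$. By convexity, and since $\pi_{\tau^+}$ is a product,
\begin{align*}
\sum_g\E\KL\big(P(\Xi_g\mid\tau_j)\,\|\,\pi_{\tau_j}(\Xi_g)\big)
&\le\sum_g\E\KL\big(P(\Xi_g\mid\tau^+)\,\|\,\pi_{\tau^+}(\Xi_g)\big)\\
&\le\E\KL\big(P(\Xi\mid\tau^+)\,\|\,P'(\Xi\mid\tau^+)\big)\le pS.\qedhere
\end{align*}
\end{proof}

Next consider the law of $\beta_j$ under $P$, given $\tau_j$ and $\Xi_g$. Put $u=y+M_g$. The other groups have law $\pi_{\tau_j}$, conditioned on the final block $u+\sum_{g'\ne g}M_{g'}$ being consistent with $\tau_j$. Together with $u$ and $\tau_j$, they determine $\beta_j$. Hence
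\[
P(\beta_j\mid\tau_j,\Xi_g)=\kappa(\beta_j\mid\tau_j,\,y+M_g)
\]
for a kernel $\kappa$ that \emph{does not depend on $y$}. If the conditioning event has probability zero, we define $\kappa(\cdot\mid\tau_j,u)=P'(\cdot\mid\tau_j)$. Thus $\kappa$ always produces a prefix in the support of $P'$.

\begin{center}
\fbox{\parbox{6in}{
\underline{Simulate}$(x)$
\begin{enumerate}
\item Choose $g$ uniformly. Draw $\beta_0$ from its true law, which does not depend on $x$. Draw $X_1,\dots,X_T$ independently and uniformly from $\Omega$.
\item For $j=1,\dots,p$:
\begin{enumerate}
\item Obtain $\alpha_j$ by running $\Alg$ on $X_1,\dots,X_T$ from the current state.
\item Make one round of measurements of $x$, determined by $\tau_j$. From the answers so far, compute a substitute $y^{(j)}\in\Z^n$ for $y$ (Section~\ref{s:meas}).
\item Using fresh randomness, draw $M$ from the law of $M_g$ under $\pi_{\tau_j}$, and then draw $\beta_j$ from $\kappa(\cdot\mid\tau_j,\,y^{(j)}+M)$.
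\end{enumerate}
\item Return the output of $\Alg$ on the last state.
\end{enumerate}}}
\end{center}

For fixed $x$ and $g$, each $\beta_j$ is generated from the preceding transcript and fresh randomness. It follows by induction that in the simulator
\begin{equation}\label{e:unif}
\text{given any prefix $\tau$, the $X_t$ are independent and uniform on $\Omega_{g,t}(\tau)$.}
\end{equation}

\begin{lemma}\label{l:sim}
Suppose that for every $g$, $j$ and $\tau_j$, the mask $M$ of step 2(c) satisfies
\begin{equation}\label{e:goal}
\TV(y+M,\;y^{(j)}+M)\le3L^{-2}.
\end{equation}
Then the simulated transcript is within distance $5/L$ of the true one.
\end{lemma}
\begin{proof}
We compare the conditional laws step by step. By~\eqref{e:unif}, the simulator draws $\alpha_j$ from $P'(\alpha_j\mid\tau_j^-)$. The true law of $\beta_j$ given $\tau_j$ is obtained by applying $\kappa$ to $y+M_g$, with $\Xi_g\sim P(\cdot\mid\tau_j)$. The simulator replaces $P(\cdot\mid\tau_j)$ by $\pi_{\tau_j}$, and $y$ by $y^{(j)}$. By Lemma~\ref{l:group} and~\eqref{e:goal}, the total error averaged over $g$ is at most $5pL^{-2}\le5/L$.
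\end{proof}

\subsection{Almost-periods of the mask}

To achieve~\eqref{e:goal}, we need to know $y$ only up to shifts that barely change the law of the mask. We now show that there are many such shifts.

Let $Z=\sum_tX_{g,t}$ under $\pi_{\tau_j}$, and put $d_j(h)=\TV(Z,Z+h)$ for $h\in\Z^n$. The function $d_j$ is even and subadditive. Define
\[
\Per_j=\{h\in\Z^n: d_i(h)\le\eta\text{ for all }i\le j\}.
\]
This set is determined by $\tau_j$, and $\Per_1\supseteq\dots\supseteq\Per_p$.

\begin{definition}
A set $J\subseteq[n]$ is \emph{$D$-free} for $\Per_j$ if no non-zero $h\in\Per_j$ with $\|h\|_\infty\le D$ is supported on $J$.
\end{definition}

If $J$ is a maximal $D$-free set, then for each $i\notin J$ there is a vector
\begin{equation}\label{e:rel}
b_i\in\Per_j,\qquad \mathrm{supp}(b_i)\subseteq J\cup\{i\},\qquad\|b_i\|_\infty\le D,\qquad b_i(i)\ge1 .
\end{equation}

\begin{lemma}\label{l:free}
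Fix $x$ and $g$. With probability at least $1-5/L$ over the simulator, for all integers $1\le D\le L$, every set $J$ that is $D$-free for $\Per_p$ has
\[
|J|\le\frac{pS+\log(6L)}{\log(D+1)} .
\]
\end{lemma}
\begin{proof}
Let $Z_t=X_1+\dots+X_t$, and condition on $\tau_j$. By~\eqref{e:unif},
\[
H(Z_t)-H(Z_{t-1})=I(X_t;Z_t)=\E_{a\sim X_t}\KL(Z_{t-1}+a\,\|\,Z_t).
\]
These increments sum to $H(Z_T)\le n\log(TL^2)\le L^3$. Define $\epsilon_{j,t}(a)=\TV(Z_{t-1}+a,Z_t)$, using the laws given $\tau_j$. By Pinsker's inequality, the average over $t$ of $\E\epsilon_{j,t}(X_t)$ is at most $\sqrt{L^3/T}=L^{-30}$. Now remove the conditioning and sum over $j$. There is a fixed $t$ with
\[
\E\sum_{j=1}^p\epsilon_{j,t}(X_t)\le L^{-29}.
\]
For this $t$, let
\[
\Omega^*=\{a\in\Omega_{g,t}(\tau_p):\epsilon_{j,t}(a)\le\eta/2\text{ for all }j\}.
\]
If $a,a'\in\Omega^*$, then $Z_{t-1}+a$ and $Z_{t-1}+a'$ are within distance $\eta$ under every $\pi_{\tau_j}$. Adding the independent blocks $X_t,\dots,X_T$ cannot increase the distance. Therefore $\Omega^*-\Omega^*\subseteq\Per_p$.

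We next show that $\Omega^*$ is large. By Markov's inequality, $\Pr[X_t\notin\Omega^*]\le2/L$. Given $\tau_p$, the set $\Omega^*$ is fixed and $X_t$ is uniform on $\Omega_{g,t}(\tau_p)$. So $|\Omega^*|\ge|\Omega_{g,t}(\tau_p)|/2$, except with probability $4/L$. Each time block $t$ is read, its consistent set is cut into at most $2^S$ parts, and a part is selected with probability proportional to its size. This multiplies the expected reciprocal of the size by at most $2^S$. Thus $\E[|\Omega|/|\Omega_{g,t}(\tau_p)|]\le2^{pS}$. By Markov's inequality again, with probability at least $1-5/L$,
\[
|\Omega^*|\ge\frac{|\Omega|}{2L\cdot2^{pS}} .
\]

Finally, let $J$ be $D$-free. The translates $\Omega^*+h$ for $h\in\{0,\dots,D\}^J$ are disjoint, since $\Omega^*-\Omega^*\subseteq\Per_p$. They lie in a box of size $(L^2+D)^n\le e|\Omega|$. Hence $(D+1)^{|J|}\le6L\cdot2^{pS}$.
\end{proof}

\subsection{The measurements}\label{s:meas}

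\begin{proof}[Proof of Theorem~\ref{t:main}]
In each case we specify step 2(b) so that~\eqref{e:goal} always holds, and so that the measurement budget is respected on the event of Lemma~\ref{l:free}. The scheme aborts if it is about to exceed the budget. By Lemmas~\ref{l:sim} and~\ref{l:free}, its total error is at most $10/L$.

\medskip\noindent\textbf{Exact case.}
In round $j$, take a maximal $1$-free set $J$ for $\Per_j$ and the vectors $b_i$ of~\eqref{e:rel}. Here $b_i(i)=1$, so
\[
y^{(j)}=y-\sum_{i\notin J}y_ib_i
\]
is supported on $J$. Each of its $|J|$ coordinates is a measurement of $y=x$ with coefficients in $\{-1,0,1\}$. By subadditivity, $d_j(y-y^{(j)})\le\|y\|_1\eta\le L^{-26}$, which gives~\eqref{e:goal}. Since $J$ is also $1$-free for $\Per_p$, Lemma~\ref{l:free} gives $|J|\le pS+\log(6L)$.

\medskip\noindent\textbf{Real case.}
Let $\lambda=L^{26}$. Let $K_j$ be the convex hull of the Euclidean unit ball and the points $\lambda b$ with $b\in\Per_j$ and $\|b\|_\infty\le L$. Let
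\[
K_j^\circ=\{\theta:|\langle\theta,z\rangle|\le1\text{ for all }z\in K_j\}
\]
be its polar. The polars increase with $j$ and lie in the unit ball.

The scheme maintains the span $V$ of all its measurement vectors. In round $j$, as long as some $\theta\in K_j^\circ$ is at distance more than $1/Q$ from $V$, it adds $\theta$ as a measurement vector. These choices depend only on $\tau_j$, so they form one round. The scheme then knows the orthogonal projection $\Pi_Vx$, and sets $y^{(j)}=\lfloor Q\,\Pi_Vx\rfloor$.

We verify~\eqref{e:goal}. The vector $h=x-\Pi_Vx$ is orthogonal to $V$ and has norm at most $1$. So $|\langle\theta,Qh\rangle|\le1$ for all $\theta\in K_j^\circ$, which means that $Qh\in K_j$. By Carath\'eodory's theorem,
\[
Qh=f+\sum_{l=0}^nc_lh_l,\qquad\|f\|_2\le1,\quad c_l\ge0,\quad\sum_lc_l\le\lambda,
\]
where $h_l\in\Per_j$ and $\|h_l\|_\infty\le L$. Therefore
\[
y-y^{(j)}=\sum_l\lfloor c_l\rfloor h_l+f',
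\]
where $f'$ is an integer vector with $\|f'\|_\infty\le2+(n+1)L\le2L^2$. Recall that $M=W_g-Z$, with the two terms independent. Shifting $Z$ by $\sum_l\lfloor c_l\rfloor h_l$ changes its law by at most $\lambda\eta=L^{-2}$. Shifting $W_g$ by $f'$ changes its law by at most $\|f'\|_1/\sigma\le2L^{-2}$. This proves~\eqref{e:goal}.

It remains to count the vectors $\theta_1,\dots,\theta_m$ chosen over all rounds. They lie in $K_p^\circ$, and $m\le n$. Take a maximal $L$-free set $J$ for $\Per_p$ and the vectors $b_i$ of~\eqref{e:rel}. By Lemma~\ref{l:free}, $|J|\le pS/\log L+2$. The subspace $U$ orthogonal to all the $b_i$ has dimension $|J|$. For $\theta\in K_p^\circ$ we have $|\langle\theta,b_i\rangle|\le1/\lambda$, and
\[
\theta-\sum_{i\notin J}\frac{\langle\theta,b_i\rangle}{b_i(i)}\,e_i\in U .
\]
So each $\theta_l$ is within $\sqrt n/\lambda$ of $U$.

Consider the matrix with rows $\theta_1,\dots,\theta_m$. Its singular values are at most $L$, and all but $|J|$ of them are at most $L/\lambda$. Their product is at least $Q^{-m}$, because each row is at distance more than $1/Q$ from the span of the earlier rows. If $m\ge|J|$, this gives
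\[
L^{-12m}\le L^m\cdot L^{-26(m-|J|)} .
\]
Hence $m\le2|J|\le2pS/\log L+4$.
\end{proof}

\section{Sparse recovery}

We first determine the number of measurements, and then transfer the result to streams.

\begin{theorem}\label{t:sparse}
Let $1\le k\le n/2$.
\begin{enumerate}
\item For every $p$, a $p$-round scheme achieving~\eqref{e:l2} makes $\Omega(k\log^{1/p}(n/k))$ measurements. The implied constant depends only on $C$.
\item For every constant $p$ there is a $p$-round scheme achieving~\eqref{e:l2} with $C=O(1)$ and $O(k\log^{1/p}(n/k))$ measurements.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:sparse}
For constant $p$, a sufficiently large constant $C$, and $k\le n^{0.99}$, the $p$-pass space complexity of~\eqref{e:l2} is $\Theta(k\log^{1+1/p}n)$ bits. The lower bound holds for every constant $C$.
\end{corollary}

\subsection{Lower bound}

Let $N=\lfloor n/k\rfloor$ and $\Gamma=1600(C+1)^2$. We use $kN$ coordinates, split into $k$ intervals of length $N$. Choose $u_j$ uniformly from the $j$th interval, independently, and let
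\[
x=\xi+w,\qquad\xi=\sum_{j=1}^ke_{u_j},\qquad w\sim N\big(0,\tfrac1{\Gamma N}I\big).
\]

\begin{lemma}\label{l:spikes}
If a $p$-round scheme with $m$ measurements outputs $x^*$ with $\|x^*-\xi\|_2^2\le k/4$ with probability $1/2$, then $\log^{1/p}N=O(1+m/k)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l:fix}, and let $d=\lfloor k/(10p)\rfloor$. In each round the analysis will reveal at most $d$ of the $u_j$. The \emph{history} consists of the answers and of everything revealed. Given the history, let $U$ be the set of unrevealed indices, so that $|U|\ge0.9k>d$. Define
\[
b=|U|\log N-H\big((u_j)_{j\in U}\big)\ge0,
\]
where the entropy is that of the posterior law. Initially $b=0$. We claim that round $r$ changes $b$ to a value $b'$ with
\begin{equation}\label{e:step}
\E[b'+k\mid\text{history}]\le O\Big(1+\frac{m_r}{d+1}\Big)(b+k).
\end{equation}

Condition on the history, and let $A$ be the matrix of round $r$. For $j\in U$, let $\rho_j$ be the probability of the realized $u_j$ given the $u_i$ with $i<j$. Let $\ell_j=\max\{0,\lceil\log(N\rho_j)\rceil\}$. The chain rule gives $\sum_j\E\log(N\rho_j)=b$. The negative part of each term has expectation at most $\max_{0<z\le1}z\log(1/z)<1$. Hence $\E\sum_j\ell_j\le b+2k$. Let $\ell$ be the $(d+1)$st largest $\ell_j$, so that
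\[
\E\ell\le\frac{b+2k}{d+1}.
\]
We reveal $\ell$, the set $D=\{j:\ell_j>\ell\}$, and $(u_j)_{j\in D}$. Note that $|D|\le d$.

For a fixed integer $t\ge0$, let $\xi_t=\sum_{j\in U}v_j$, where $v_j=e_{u_j}\mathbf 1[\ell_j\le t]$. Let $\bar v_j=\E[v_j\mid u_i,\ i<j]$. The entries of $\bar v_j$ are at most $2^t/N$ and sum to at most $1$, and the $\bar v_j$ have disjoint supports. As $A$ has orthonormal rows,
\[
\Big\|A\sum_j\bar v_j\Big\|_2^2\le\frac{2^tk}N .
\]
The vectors $v_j-\bar v_j$ are martingale differences, so
\[
\E\Big\|A\sum_j(v_j-\bar v_j)\Big\|_2^2\le\sum_j\E\|Av_j\|_2^2\le\frac{2^t}N\|A\|_F^2\le\frac{2^tm_r}N .
\]
Put $\mu=\sqrt{\Gamma N}A\xi_\ell$. Summing over the possible values of $\ell$,
\[
\E[4^{-\ell}\|\mu\|_2^2]\le\Gamma N\sum_{t\ge0}4^{-t}\E\|A\xi_t\|_2^2\le4\Gamma(m_r+k).
\]

After we subtract the revealed spikes and rescale, the answer in round $r$ is $Y=\mu+N(0,I)$. Its noise is independent of the $u_j$ and the history, because the rows of $A$ are orthogonal to all earlier rows. Lemma~\ref{l:channel} bounds the information in $(\ell,Y)$. Revealing $D$ and $(u_j)_{j\in D}$ adds at most $k+\E|D|\log N$ bits, and the second term cancels against the decrease of $|U|\log N$. Thus
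\[
\E b'\le b+k+1+(m_r+1)\frac{b+2k}{d+1}+4\Gamma(m_r+k).
\]
Since $d+1\le k$, this implies~\eqref{e:step}.

The average of $m_r/(d+1)$ over the rounds is at most $2+20m/k$. By the AM--GM inequality, the final value of $b$ satisfies $\E[b+k]\le k\cdot O(1+m/k)^p$.

To conclude, guess $u_j$ to be the position of the largest entry of $x^*$ in the $j$th interval. Each wrong guess contributes at least $1/2$ to $\|x^*-\xi\|_2^2$. So with probability at least $4^{-p}/2$, at least $k/2$ guesses are right, and at least $0.4k$ of them have $j\in U$. Applying Fano's inequality to each $j\in U$, given the final history, yields $\E[b+k]\ge0.2\cdot4^{-p}k\log N$. Comparing the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sparse}, part 1]
With probability at least $0.99$ we have $(C+1)\|w\|_2\le\sqrt k/4$. In that case~\eqref{e:l2} gives $\|x^*-\xi\|_2\le\sqrt k/4$, so Lemma~\ref{l:spikes} applies. Also $m\ge k$, since a Gaussian vector on $k$ fixed coordinates must be recovered exactly. Together these give the bound.
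\end{proof}

\subsection{Upper bound}

As in~\cite{IPW,KP19}, each round hashes the remaining coordinates and keeps the heavy buckets, which raises the signal-to-noise ratio for the next round. Constants in this subsection depend on $p$. Each of the $O(p)$ probabilistic estimates may be taken to fail with an arbitrarily small constant probability.

\begin{lemma}\label{l:gauss}
Let $F\ge32$ and $B\ge1$, and let $y$ have dimension at most $kF^B$. Then $O(kB)$ non-adaptive measurements yield a $k$-sparse $\hat y$ with $\|y-\hat y\|_2^2\le O(F^2)\err(y,k)$.
\end{lemma}
\begin{proof}
If the dimension is below $2k$, read $y$ directly. Otherwise let $A$ be a standard Gaussian matrix with $m\ge4k$ rows. By~\cite[Proposition A.3]{HMT}, any fixed $2k$ columns have least singular value below $\sqrt m/F$ with probability at most $(2e/F)^{m/2}\le F^{-m/4}$. There are at most $F^{4kB}$ sets of $2k$ columns, so for a suitable $m=O(kB)$ this happens for none of them.

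Let $\hat y$ minimize $\|A\hat y-Ay\|_2$ over $k$-sparse vectors, and let $y'$ be the best $k$-sparse approximation of $y$. Then
\[
\frac{\sqrt m}F\|\hat y-y'\|_2\le\|A(\hat y-y')\|_2\le2\|A(y-y')\|_2=O(\sqrt m)\,\|y-y'\|_2,
\]
where the last step is Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sparse}, part 2]
Let $B=\log^{1/p}(n/k)$, $F_r=32^{B^{r-1}}$ and $k_r=2^{r-1}k$. Starting from $U_1=[n]$, we maintain a set $U_r$ with
\begin{equation}\label{e:inv}
E_r:=\err(x_{U_r},k_r)=O(\err(x,k)/F_r^2).
\end{equation}
In round $r<p$, let $D=\lceil F_{r+1}^8\rceil$. Hash $U_r$ randomly into $k_rD$ buckets, and let $y$ be the vector of bucket sums taken with random signs. Apply Lemma~\ref{l:gauss} to $y$ with $F=F_r$ and sparsity $k_r$, using $O(kB)$ measurements. Let $U_{r+1}$ be the union of the buckets in the support of $\hat y$. Let $H$ be the set of the top $k_r$ coordinates of $x_{U_r}$.

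\emph{What is discarded.} The coordinates outside $H$ contribute a vector of squared norm $O(E_r)$ to $y$. So $\err(y,k_r)=O(E_r)$, and the contribution of $H$ to the discarded buckets has squared norm $O(F_r^2E_r)=O(\err(x,k))$. Only $O(k/D)=O(k2^{-B})$ elements of $H$ share a bucket with another element of $H$. Apart from these, the discarded coordinates therefore have squared mass $O(\err(x,k))$.

\emph{What is kept.} Call $i\in U_r\setminus H$ \emph{large} if $x_i^2>E_r/(k_r\sqrt D)$, and \emph{small} otherwise. There are at most $k_r\sqrt D$ large coordinates. So those that share a bucket with another large coordinate have expected squared mass at most $E_r/\sqrt D$. If $\nu_h$ is the squared mass of the small coordinates in bucket $h$, then
\[
\E\sum_h\nu_h^2\le\frac{E_r^2}{k_r\sqrt D}+\frac{E_r^2}{k_rD}.
\]
By Markov's inequality and Cauchy--Schwarz, the $\nu_h$ of any $k_r$ buckets sum to $O(E_rD^{-1/4})$. Remove from $U_{r+1}$ the set $H$ and the at most $k_r$ large coordinates that share a bucket with no other large one. What remains has squared mass $O(E_rD^{-1/4})=O(E_r/F_{r+1}^2)$. This proves~\eqref{e:inv} for $r+1$.

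In round $p$, apply Lemma~\ref{l:gauss} to $x_{U_p}$ with $F=F_p$ and sparsity $k_p$. This is allowed because $n\le kF_p^B$. In the same round, apply it to $x_{[n]\setminus U_p}$ with $F=32$ and sparsity $k'=\lfloor C'k2^{-B}\rfloor$, for a large constant $C'$. If $k'=0$, use the estimate zero instead. The second call costs $O(k2^{-B}(B^p+B))=O(k)$ measurements. Both estimates have squared error $O(\err(x,k))$, and we output their sum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sparse}]
For the upper bound, round the Gaussian matrices to $O(\log n)$ bits per entry. Since $F_r\le n^5$, both estimates in the proof of Lemma~\ref{l:gauss} hold for the rounded matrices up to a factor of $2$. Each measurement, and the name of each kept bucket, takes $O(\log n)$ bits.

For the lower bound, we may assume $pS\le n^3$. Apply the real case of Theorem~\ref{t:main} with $L=n^3$ to $x/n$, where $x=\xi+w$. Suppose $(C+1)\|w\|_2\le\sqrt k/4$. Then $\|x/n\|_2\le1$, and the rescaled frequency vector is within $n^{-2}$ of $x$. A correct output, rescaled in the same way, is within $(C+1)(\|w\|_2+n^{-2})\le\sqrt k/2$ of $\xi$. The scheme thus meets the hypothesis of Lemma~\ref{l:spikes}, since $2/3-0.01-10/L>1/2$. So $2pS/\log L+4=\Omega(k\log^{1/p}n)$.
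\end{proof}

\section{Finding the majority item in a data stream}

In the \textsf{Majority} problem, the stream is strict and some coordinate satisfies $x_j>\|x\|_1/2$. The goal is to output $j$.

\begin{theorem}\label{t:maj}
The $p$-pass space complexity of \textsf{Majority} is $\Theta(\log^{1+1/p}n)$ bits. The implied constants do not depend on $p$.
\end{theorem}

\begin{proof}[Proof of the upper bound]
We adapt the shrinking procedure of~\cite{IPW}. Let $B=\lceil\log^{1/p}n\rceil\ge2$. We keep a set $U\ni j$ and an integer $D$, initially $[n]$ and $2$, such that
\[
(D-1)\|x_{U\setminus\{j\}}\|_1<\|x_U\|_1/2 .
\]
Under this invariant, for any $h:[n]\to[D]$, the nearest integer to $\sum_{i\in U}h(i)x_i/\sum_{i\in U}x_i$ is $h(j)$.

In each pass we compute $h(j)$ for $4B$ random functions $h$, keep the indices that agree with $j$ under all of them, and replace $D$ by $D^B$. In terms of the new $D$, every other index survives with probability $D^{-4}$. So the other survivors have mass below $x_j/(2D)$, and the invariant persists, except with probability $2D^{-3}$. These probabilities sum to less than $0.1$. We stop once $D\ge n$, which takes at most $p$ passes. Then $U=\{j\}$ except with probability $n^{-3}$. The counters and the stored hash values take $O(B\log n)$ bits.
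\end{proof}

For the lower bound, let $t=\lceil\log\log n\rceil$ and $\sigma_j=1/(200j^2\log n)$. Draw $u_1,\dots,u_t$ and $z=(z_1,\dots,z_n)$ with independent uniform entries in $[n]$. Let $\gamma_j,\gamma'_i$ be independent standard Gaussians. For $a\in[t]$, define
\[
x^a=\sum_{j=a}^t20^{t-j}e_{u_j}+w,\qquad
w=\sum_{j=1}^n\sigma_j(\log n+\gamma_j)e_{z_j}+\sigma_n\sum_{i=1}^n(\log n+\gamma_i')e_i .
\]
With probability $1-o(1)$ we have $w\ge0$ and $\|w\|_1\le1/20$. Coordinate $u_a$ then holds at least a $0.905$ fraction of $\|x^a\|_1$. The geometric sequence of spikes is borrowed from~\cite{DIPW}, and is needed only to control the first round.

\begin{lemma}\label{l:maj}
Let $p\le t$ and $m\le\log^2n$, and let $a$ be uniform in $[t]$. If a $p$-round scheme with $m$ measurements outputs $u_a$ on input $x^a$ with probability $1/2$, then $s=\lceil m/p\rceil=\Omega(\log^{1/p}n)$.
\end{lemma}

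To prove this, apply Lemma~\ref{l:fix} and fix $a$ for now. Let $Y_r$ be the answers in round $r$. Let $A$ be the matrix of all rows used in rounds $1,\dots,r$, with columns $A_i$. Given $z$, the vector $w$ is Gaussian with a diagonal covariance $\Delta$. Put
\[
\Sigma_j=\sigma_n^2I+\sum_{l\le j}\sigma_l^2A_{z_l}A_{z_l}^\top,\qquad
F_r(i)=1+\big(A_i^\top\Sigma_n^{-1}A_i\big)^{1/2}.
\]
Then $\Sigma_n=A\Delta A^\top$, and $F_r$ is determined by $(Y_{<r},z)$. The value $F_r(i)$ says how far a unit spike at $i$ would stand out from the noise. The next lemma shows that few coordinates stand out, however the scheme adapts.

\begin{lemma}\label{l:cover}
If $i$ is uniform in $[n]$ and independent of everything else, then $\E F_r(i)^{1/8}\le\log^{O(1)}n$.
\end{lemma}
\begin{proof}
Call $j$ \emph{new} if $\sigma_j^2A_{z_j}^\top\Sigma_{j-1}^{-1}A_{z_j}>1$. Then $\det\Sigma_j>2\det\Sigma_{j-1}$. Since $\sigma_n^2I\preceq\Sigma_j\preceq I$, there are $O(m\log n)$ new indices. Also, each measurement contains fresh Gaussian noise of variance $\sigma_n^2$, coming from $\gamma'$. So Lemma~\ref{l:channel} gives $I(z;Y_{<r})=O(m\log n)$. Let $J=O(\log^3n)$ bound both quantities.

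Let $K\le n$, and let $j$ be uniform in $[K]$. Then $j$ is new with probability at most $J/K$. By the chain rule and Pinsker's inequality, the law of $z_j$ given $(Y_{<r},z_{<j})$ is on average within $\sqrt{J/K}$ of uniform. Both $A$ and $\Sigma_{j-1}$ are determined by $(Y_{<r},z_{<j})$. Replacing $z_j$ by $i$ therefore gives
\[
\Pr\big[\sigma_j^2A_i^\top\Sigma_{j-1}^{-1}A_i>1\big]\le J/K+\sqrt{J/K}.
\]
Since $\Sigma_n\succeq\Sigma_{j-1}$ and $\sigma_j\ge\sigma_K$, we get
\[
\Pr\big[F_r(i)>1+200K^2\log n\big]\le2\sqrt{J/K}.
\]
This also holds for $K>n$, because $F_r\le1+1/\sigma_n$. Summing over powers of two $K$ bounds the moment.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:maj}]
Let $b_r$ be the average over $a$ of $I(u_a;Y_{\le r}\mid z)$, computed on input $x^a$. Thus $b_0=0$. By~\eqref{e:dv} and Lemma~\ref{l:cover},
\[
\E\log F_r(u_a)\le8\,I(u_a;Y_{<r}\mid z)+O(t).
\]
Condition on $z$ and $u_{>a}$. The input is then a known vector plus $20^{t-a}e_{u_a}+N(0,\Delta)$. Orthonormalize the rows of $A\Delta^{1/2}$ in order. Given $Y_{<r}$, round $r$ is equivalent to observing $\mu+N(0,I)$ in at most $m_r$ dimensions, with fresh noise. Here $\|\mu\|_2$ is at most the length of the projection of $20^{t-a}\Delta^{-1/2}e_{u_a}$ onto the row space of $A\Delta^{1/2}$. That length is $20^{t-a}(F_r(u_a)-1)$.

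Conditioning on the independent variables $u_{>a}$ can only increase the information about $u_a$. So Lemma~\ref{l:channel} and the chain rule give
\begin{equation}\label{e:rec}
b_r\le O(1)\sum_{l=1}^rm_l\,(t+b_{l-1}).
\end{equation}

For $r=1$ we can save the factor $t$. The first matrix is fixed, so known spikes can be subtracted from its answers. Hence $I(u_a;Y_1\mid z)$ on input $x^a$ equals $I(u_a;Y_1\mid z,u_{<a})$ on input $x^1$. Summing over $a$,
\[
t\,b_1=I(u_1,\dots,u_t;Y_1\mid z)\quad\text{on input }x^1 .
\]
In this channel $\|\mu\|_2\le20^t\sum_jF_1(u_j)$, and the $u_j$ are independent of $F_1$. By Lemma~\ref{l:cover},
\[
\E\log\sum_jF_1(u_j)\le8\log\sum_j\E F_1(u_j)^{1/8}=O(t).
\]
So Lemma~\ref{l:channel} gives $b_1=O(m_1)$.

Since every $m_r\ge s$, we have $t\le(t/s)m_1$ and $m_1t\le(t/s)m_1m_2$. Induction using~\eqref{e:rec} now shows, for a constant $C_1$ and all $r\ge1$, that
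\[
t+b_r\le(1+t/s)\,C_1^r\,m_1\cdots m_r .
\]
Fano's inequality gives $b_p\ge\frac12 4^{-p}\log n-1$, and AM--GM gives $m_1\cdots m_p\le(2s)^p$. Hence, for a constant $C_2$,
\[
\log n\le(1+t/s)(C_2s)^p .
\]
If $s\ge t$, the first factor is at most $2$. If $s<t$, the inequality forces $p=\Omega(t/\log t)$, so the first factor is at most $2^p$. In both cases $\log n\le(2C_2s)^p$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:maj}]
The inputs $e_1,\dots,e_n$ show that $2^S\ge2n/3$. This suffices when $p>t$, since then $\log^{1/p}n\le2$. So assume $p\le t$ and $S\le\log^2n$.

Apply the real case of Theorem~\ref{t:main} to $20^{-t}x^a$, with $L=n^3$. With probability $1-o(1)$, this vector is non-negative and lies in the unit ball. The stream is then strict, and $u_a$ holds at least $90\%$ of the mass of its frequency vector. We obtain a scheme with $m\le2pS/\log L+4\le\log^2n$ measurements that outputs $u_a$ with probability $2/3-o(1)$. Lemma~\ref{l:maj} gives $2S/\log L+5=\Omega(\log^{1/p}n)$. Together with $S=\Omega(\log n)$, this proves the theorem.
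\end{proof}

In these streams, $u_a$ holds at least $90\%$ of $\|x\|_q^q$ for every $q\ge1$. The lower bound therefore also applies to $\ell_q$ heavy hitters and $\ell_q$ sampling.

\begin{remark}
The duplicate-finding algorithm of~\cite{IPW} works by finding a positive coordinate of a vector whose sum is positive. On turnstile streams, doing this in $O(\log n)$ bits requires $\Omega(\log\log n)$ passes. To see this, use the input $(e_{u_t}-w)/2$. With probability $1-o(1)$, its sum is positive and $u_t$ is its only positive coordinate, even after a perturbation of norm $n^{-3}$. The proof of~\eqref{e:rec} is unchanged, and gives $\log n\le t\cdot O(s)^p$, where $s=O(1)$. The duplicate problem itself has short streams with no deletions. Theorem~\ref{t:main} does not apply to it, and we leave its pass complexity open.
\end{remark}

\begin{thebibliography}{GLWYZ25}

\bibitem[AHLW16]{AHLW} Y.~Ai, W.~Hu, Y.~Li, and D.~P. Woodruff. New characterizations in turnstile streams with applications. \emph{CCC}, 2016.

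\bibitem[Cha02]{Cha} M.-C. Chang. A polynomial bound in Freiman's theorem. \emph{Duke Math. J.}, 113, 2002.

\bibitem[CS10]{CS} E.~Croot and O.~Sisask. A probabilistic technique for finding almost-periods of convolutions. \emph{Geom. Funct. Anal.}, 20, 2010.

\bibitem[DIPW10]{DIPW} K.~Do Ba, P.~Indyk, E.~Price, and D.~P. Woodruff. Lower bounds for sparse recovery. \emph{SODA}, 2010.

\bibitem[DPW13]{DPW} R.~DeVore, G.~Petrova, and P.~Wojtaszczyk. Greedy algorithms for reduced bases in Banach spaces. \emph{Constr. Approx.}, 37, 2013.

\bibitem[Gan08]{Gan} S.~Ganguly. Lower bounds on frequency estimation of data streams. \emph{CSR}, 2008.

\bibitem[GLWYZ25]{GLWYZ} E.~Gribelyuk, H.~Lin, D.~P. Woodruff, H.~Yu, and S.~Zhou. Lifting linear sketches: Optimal lower bounds and adversarial robustness. \emph{STOC}, 2025.

\bibitem[HLY19]{HLY} K.~Hosseini, S.~Lovett, and G.~Yaroslavtsev. Optimality of linear sketching under modular updates. \emph{CCC}, 2019.

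\bibitem[HMT11]{HMT} N.~Halko, P.-G. Martinsson, and J.~A. Tropp. Finding structure with randomness: Probabilistic algorithms for constructing approximate matrix decompositions. \emph{SIAM Review}, 53, 2011.

\bibitem[IPW11]{IPW} P.~Indyk, E.~Price, and D.~P. Woodruff. On the power of adaptivity in sparse recovery. \emph{FOCS}, 2011. arXiv:1110.3850.

\bibitem[JLY26]{JLY} C.~Jiang, Y.~Liu, and H.~Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. arXiv:2604.22052, 2026.

\bibitem[JST11]{JST} H.~Jowhari, M.~Sa\u{g}lam, and G.~Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. \emph{PODS}, 2011.

\bibitem[KP19]{KP19} A.~Kamath and E.~Price. Adaptive sparse recovery with limited adaptivity. \emph{SODA}, 2019.

\bibitem[KP20]{KP20} J.~Kallaugher and E.~Price. Separations and equivalences between turnstile streaming and linear sketching. \emph{STOC}, 2020.

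\bibitem[KV83]{KV} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: Boundary and entropy. \emph{Ann. Probab.}, 11, 1983.

\bibitem[LNW14]{LNW} Y.~Li, H.~L. Nguyen, and D.~P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. \emph{STOC}, 2014.

\bibitem[PW13]{PW} E.~Price and D.~P. Woodruff. Lower bounds for adaptive sparse recovery. \emph{SODA}, 2013.

\bibitem[Raz98]{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27, 1998.

\end{thebibliography}

\end{document}
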